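\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\renewcommand{\theclaim}{\arabic{claim}}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\parag}[1]{\paragraph*{\em #1}}

\title{Domain boundaries in Toom's cellular automaton:\\ exact coarsening laws in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

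\begin{document}
\maketitle

\begin{abstract}
Toom's cellular automaton replaces each spin of $\Z^2$ by the majority of itself and its northern and eastern neighbours. We determine how it coarsens from fair coin flips. Two neighbouring spins disagree at time $t$ with probability asymptotic to $3\sqrt3/(\pi t)$. When space and time are rescaled by the same factor, the spacetime diagram converges in law to a self-similar random field with polygonal domain boundaries. The persistence exponent is $1$, and the autocorrelation exponent in the frame drifting with the pattern is $5/4$. A spectral argument shows that the decay rate $1/t$ is optimal: a variant of Toom's rule converges to the checkerboard as fast as any cellular automaton can, up to a constant factor. We also prove that domain boundaries die out from every stationary initial measure with finitely many infinite clusters. The proofs rest on exact identities between the automaton and percolation in triangles.
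\end{abstract}

A cellular automaton (CA) started from noise often breaks up into ordered domains, which then grow as their boundaries are eliminated. This is called \emph{coarsening}. In one dimension the boundaries are particles, and for a few rules their statistics are known precisely; for example, their density decays like $t^{-1/2}$ in elementary rule 184 \cite{BF} and in the three-colour cyclic automaton \cite{Fisch}. In the plane the boundaries are interacting curves, and much less has been proved. Pivato \cite{Pivato}, having explained why certain domain boundaries cannot disappear, asked for naturally occurring multidimensional CA with nontrivial defect dynamics. He also asked when the defects thin out, so that the CA converges in measure to a subshift (questions 3, 5 and 6 of his Conclusion). For any candidate rule, the physics of phase ordering \cite{Bray} suggests four things that one should determine:
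\begin{enumerate}
\item How fast does the density of domain boundaries decay?
\item Could another CA do better?
\item Does the pattern of domains have a scaling limit, and what does it look like?
\item How quickly is the initial configuration forgotten?
\end{enumerate}

We answer these questions for one of the best known two-dimensional CA, \emph{Toom's rule} \cite{Toom}:
\[
\Phi(\ba)_z\ :=\ \maj\,(a_z,\ a_{z+e_1},\ a_{z+e_2}),\qquad \ba\in\{\pm1\}^{\Z^2}.
\]
In \S\ref{S:Y} we express the spacetime diagram of $\Phi$, and the number of times a site changes colour, in terms of the clusters of the initial configuration. In \S\ref{S:density} we prove that, if $\ba$ consists of fair coin flips, then
\[
\Prb\big[\Phi^t(\ba)_0\neq\Phi^t(\ba)_{e_1}\big]\ \sim\ \frac{3\sqrt3}{\pi\,t}\qquad(t\to\infty).
\]
We also treat general stationary initial measures, and show that a rational eigenvalue of a subshift prevents any CA from approaching it at a rate faster than $1/t$. In \S\ref{S:limit} we construct the scaling limit, which establishes the `dynamic scaling hypothesis' for this model, and we show that its domain boundaries are polygonal. In \S\ref{S:memory} we compute the persistence and autocorrelation exponents, and the time needed to detect a small bias.

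\parag{Background:}
G\'acs \cite{Gacs} observed that $\Phi$ neither merges nor splits the clusters of the triangular lattice. Bu\v{s}i\'c, Fat\`es, Mairesse and Marcovici \cite{BFMM} combined this with subcritical percolation to show that a \emph{biased} Bernoulli measure converges to the constant configuration of the majority colour. That is the closest earlier work. It does not cover the unbiased case, in which neither colour wins. The same majority step is known to game theorists as Schensted's reduction for the game of Y \cite{ST,KP}. Thus Lemma \ref{L:reduce} and Proposition \ref{P:Y}(a) are known in substance, and we include their short proofs. What we add is the counting identity in Proposition \ref{P:Y}(b), and the passage from these identities to the long-time behaviour of $\Phi$. This passage uses deep results on critical percolation, which are listed below.

Physicists have long related planar coarsening to percolation on heuristic grounds. Fisher and Huse \cite{FH} proposed the autocorrelation exponent $5/4$ for Ising-like systems in this way; see also \cite{ABCS}. Ballistic coarsening was observed numerically in directed Ising models in \cite{GP}. Percolation scaling limits for certain CA which freeze were obtained in \cite{CNS}. We know of no earlier determination of the coarsening rate or the scaling limit of Toom's rule.

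\subsubsection*{Preliminaries \& Notation}

Let $\sA:=\{\pm1\}$; its elements are \emph{colours}. For $\ba\in\sA^{\Z^2}$ we write $\ba^t:=\Phi^t(\ba)$. The symbols $\Prb$ and $\E$ refer to the uniform Bernoulli measure unless stated otherwise. A measure is \emph{stationary} if it is invariant under the shifts $\sigma^z$, $z\in\Z^2$. The letters $c,C$ denote positive constants which may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

\parag{Triangles and clusters:}
Two sites are \emph{adjacent} if they differ by $\pm e_1$, $\pm e_2$ or $\pm(e_1-e_2)$. This is the triangular lattice. For geometric purposes we place the site $(i,j)$ at the point $(i+j/2,\ j\sqrt3/2)$ of the plane. \emph{Row $s$} is the line $\{i+j=s\}$. For $z\in\Z^2$ and $t\ge0$, let
\[
T(z,t)\ :=\ z+\{(i,j)\ ;\ i\ge0,\ j\ge0,\ i+j\le t\},\qquad T_t:=T(0,t),\qquad \Delta(z):=T(z,1).
\]
The equilateral triangle $T(z,t)$ has a \emph{bottom} side ($j=0$), a \emph{left} side ($i=0$) and a \emph{far} side ($i+j=t$). A \emph{cluster} of $\ba$ in a set $V$ is a maximal connected monochromatic subset of $V$. A cluster in a triangle is a \emph{Y-cluster} if it meets all three sides.

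\parag{Percolation:}
Under $\Prb$, the configuration $\ba$ is critical site percolation. We use planar duality, the Harris and BK inequalities, and the Russo--Seymour--Welsh (RSW) estimates freely; see \cite{Nolin}. We also need the following results.

\begin{description}
\item[(P1)] There is $\alpha>0$ such that an annulus with radii $1\le r<R$ has a monochromatic crossing with probability at most $C(r/R)^\alpha$. (This follows from RSW.)

\item[(P2)] Consider a half-annulus with radii $1\le r<R$, bounded by a lattice line whose sites it includes. Call it \emph{blocked} if one of its clusters joins the two semicircles without meeting that line. By duality, such a cluster is flanked by two crossings of the other colour. The half-plane three-arm estimate \cite[Appendix A]{LSW}, \cite{Nolin} therefore gives $\Prb[\text{blocked}]\le C(r/R)^2$.

\item[(P3)] Let $\pi_4(n)$ be the probability that four disjoint paths of alternating colours lead from the neighbours of a site to distance $n$. Then $\pi_4(n)=n^{-5/4+o(1)}$ \cite{SmW}. Requiring the four arms to continue along prescribed disjoint corridors, of fixed shape and of size proportional to $n$, costs only a constant factor. This is Kesten's separation and extension of arms \cite{Kesten,Nolin}.

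\item[(P4)] A \emph{quad} is a polygon with two disjoint boundary arcs, and a \emph{crossing} joins the two arcs inside the polygon. The quad has \emph{cross-ratio} $\eta$ if a conformal map onto the upper half-plane sends the arcs to $[0,\eta]$ and $[1,\infty]$. If finitely many lattice quads converge, after a common rescaling with mesh tending to zero, then their crossing events converge jointly in law. The limit depends only on the limiting quads \cite{CN,SS}, \cite[\S2]{GPS}. For a single quad, as $\eta\to0$, the limiting probability of a $+$ crossing is $\asymp\eta^{1/3}$ (Cardy's formula \cite{Smirnov}). The limiting probability of crossings of both colours is $\asymp\eta$, because it is the difference between the formulas of Cardy and Watts \cite{Dubedat,ShW}.

\item[(P5)] The expected number of $+$ clusters which cross a quad converges, as the mesh tends to zero, to a function $g(\eta)$ such that
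\[
g(\eta)-\frac{\sqrt3}{4\pi}\log\frac1{1-\eta}\quad\text{has a finite limit as }\eta\to1 .
\]
This follows from the explicit formula of Hongler and Smirnov \cite[Proposition 1]{HS}.

\item[(P6)] Suppose instead that the sites are independently $+$ with probability $\beta>1/2$. There is a length $L(\beta)$, equal to $(\beta-1/2)^{-4/3+o(1)}$ as $\beta\downarrow1/2$, with the following two properties, in which the constants do not depend on $\beta$. The RSW estimates hold for both colours at scales up to $L(\beta)$. An $n\times2n$ parallelogram has a $-$ crossing in the short direction with probability at most $Ce^{-cn/L(\beta)}$. See \cite{Kesten,SmW} and \cite[\S7]{Nolin}.
\end{description}

\section{Domains and the Game of Y}\label{S:Y}

\begin{lemma}\label{L:reduce}
Let $t\ge1$. The clusters of $\ba$ in $T(z,t)$ with at least two sites are in bijection with the clusters of $\Phi(\ba)$ in $T(z,t-1)$. Corresponding clusters have the same colour and meet the same sides.
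\end{lemma}

\begin{proof}
Take $z=0$. If $y\in T_{t-1}$ then $\Delta(y)\subseteq T_t$, and each edge of $T_t$ lies in exactly one such $\Delta(y)$. Distinct triangles $\Delta(y)$ and $\Delta(y')$ meet if and only if $y$ and $y'$ are adjacent, and then they share one site.

For a cluster $D$ with at least two sites, let $D'$ be the set of $y\in T_{t-1}$ such that $\Delta(y)$ contains at least two sites of $D$. The sets $D'$ are nonempty and partition $T_{t-1}$, and $\Phi(\ba)$ has the colour of $D$ on $D'$. Each $D'$ is connected, because two edges of $D$ with a common endpoint lie in triangles which meet.

To see that $D'$ is a whole cluster, let $y,y'\in T_{t-1}$ be adjacent, with $\Phi(\ba)_y=\Phi(\ba)_{y'}=\xi$. We must show that the sites of colour $\xi$ in $\Delta(y)\cup\Delta(y')$ form a connected set. This is clear if the shared site has colour $\xi$. Otherwise the four remaining sites all have colour $\xi$, and they include an adjacent pair with one site in each triangle. This pair is $\{y+e_2,\,y'+e_2\}$ if $y'-y=\pm e_1$; it is $\{y+e_1,\,y'+e_1\}$ if $y'-y=\pm e_2$; and it is $\{y,y'\}$ otherwise.

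Finally, $\Delta(y)$ has two sites on a given side of $T_t$ if $y$ lies on the corresponding side of $T_{t-1}$, and none otherwise. Hence $D$ and $D'$ meet the same sides.
\end{proof}

Let $K_t(\ba)$ be the number of clusters of $\ba$ in $T_t$, of either colour, which meet both the bottom side and the left side.

\begin{prop}\label{P:Y}
Let $\ba\in\sA^{\Z^2}$ and $t\ge0$.
\begin{enumerate}
\item[\bf(a)] Each $T(z,t)$ contains exactly one Y-cluster of $\ba$, and its colour is $a^t_z$.
\item[\bf(b)] $\#\{0\le s<t\ ;\ a_0^{s+1}\ne a_0^s\}\ =\ K_t(\ba)-1$.
\item[\bf(c)] $a_0^0=a_0^1=\dots=a_0^t$ if and only if a monochromatic path of $\ba$ in $T_t$ joins $0$ to the far side.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf(a)} If $t\ge1$, no single site lies on all three sides. Apply Lemma \ref{L:reduce} $t$ times.

{\bf(b)} The only site on both the bottom and left sides is $0$. For $t\ge1$, the set $\{0\}$ is a cluster in $T_t$ exactly when $a_{e_1}=a_{e_2}\ne a_0$, that is, when $a_0^1\ne a_0^0$. So Lemma \ref{L:reduce} gives
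\[
K_t(\ba)=K_{t-1}(\ba^1)+\mathbf 1[a_0^1\ne a_0^0].
\]
Iterate, and note that $K_0=1$.

{\bf(c)} Such a path, stopped when it first reaches row $s$, meets all three sides of $T_s$. So $a_0^s=a_0$ for all $s\le t$, by (a). Conversely, if the colour never changes, then $K_t=1$ by (b). Both the cluster of $0$ and the Y-cluster are counted by $K_t$, so they coincide.
\end{proof}

\begin{example}
Suppose that the $+$ sites of $\ba$ form a finite connected set $D$, and let $T(z,t_0)$ be the smallest triangle of our family containing $D$. Then $D$ meets all three sides of this triangle, and of no larger one. So the droplet is present at time $t_0$ and has vanished at time $t_0+1$.
\end{example}

\parag{Symmetric coordinates:}
For $p\in\R^3$, let $\tau(p):=p_1+p_2+p_3$, and let $f_1,f_2,f_3$ be the unit vectors. For $p\in\Z^3$ with $\tau(p)\ge0$, let $U(p)$ be the colour of the Y-cluster of $\ba$ in
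\[
T[p]\ :=\ \{(i,j)\ ;\ -i\le p_1,\ \ -j\le p_2,\ \ i+j\le p_3\}.
\]
By Proposition \ref{P:Y}(a), $U(p)=a^{\tau(p)}_{(-p_1,-p_2)}$. Thus $U$ is the spacetime diagram, and $\tau$ is time. Rotating $\ba$ through $2\pi/3$ permutes the three coordinates of $U$ cyclically.

Let $\mu$ be a stationary measure. For $k=1,2,3$, define
\[
q_k(t):=\mu[U(p+f_k)\ne U(p)]\quad\text{(for any $p$ with $\tau(p)=t$)},\qquad
\rho(t):=\mu[a^t_0\ne a^t_{e_1}].
\]
We call $\rho(t)$ the \emph{boundary density}. The local rule says that $U(p)$ is the majority of the three values $U(p-f_k)$. Two of these values differ exactly when one of the two differs from $U(p)$, and at most one of the three can do so. This gives the first of the following identities. The second is Proposition \ref{P:Y}(b).
\begin{equation}\label{e:rho}
\rho(t)=q_1(t)+q_3(t),\qquad\qquad \int K_t\,d\mu\ =\ 1+\sum_{s<t}q_3(s).
\end{equation}

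\begin{lemma}\label{L:mono}
For every stationary measure, $\rho(t)$ is nonincreasing in $t$.
\end{lemma}

\begin{proof}
The law of $\ba^t$ is again stationary, so it suffices to show that $\rho(1)\le\rho(0)$. The event $\{a_y\ne a_{y+e_1}\}$ is the disjoint union of
\[
A_y:=\{a_y=a_{y+e_2}\ne a_{y+e_1}\}\quad\text{and}\quad B_y:=\{a_{y+e_1}=a_{y+e_2}\ne a_y\}.
\]
If $a^1_0\ne a^1_{e_1}$, then the site $e_1$ is outvoted either in $\Delta(0)$ or in $\Delta(e_1)$, so that $A_0$ or $B_{e_1}$ occurs. Hence $\rho(1)\le\mu[A_0]+\mu[B_{e_1}]=\mu[A_0]+\mu[B_0]=\rho(0)$.
\end{proof}

\section{The Density of Domain Boundaries}\label{S:density}

In the terminology of \cite{Pivato}, a boundary between the two constant phases is an \emph{interface}, and a boundary between the two checkerboards is a \emph{dislocation}. We consider each in turn.

\subsection{Interfaces}

\begin{thm}\label{T:density}
For the uniform Bernoulli measure,
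\[
\lim_{t\to\infty}t\,\rho(t)\ =\ \frac{3\sqrt3}{\pi}.
\]
\end{thm}

\begin{proof}
The measure is rotation invariant, so $q_1=q_2=q_3=:q$. By (\ref{e:rho}), $\rho=2q$, and by Lemma \ref{L:mono}, $q$ is nonincreasing. Let $\kappa:=3\sqrt3/(2\pi)$. Fix $\theta>1$ and write $t':=\lfloor\theta t\rfloor$.

\begin{claim}
$\E K_{t'}-\E K_t\to\kappa\log\theta$ as $t\to\infty$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix a small $\varepsilon>0$ and let $m:=\lfloor\varepsilon t\rfloor$. For $u\in\{t,t'\}$, write $K_u=M_u+R_u$, where $M_u$ counts the clusters in $T_u$ which meet the left side and contain a site $(i,0)$ with $i\ge m$.

Let $\eta_\varepsilon$ be the cross-ratio of the unit equilateral triangle whose two arcs are the left side and the segment $[\varepsilon,1]$ of the bottom side. Applying (P5) to each colour gives
\[
\E M_t\to2g(\eta_\varepsilon),\qquad \E M_{t'}\to2g(\eta_{\varepsilon/\theta}).
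\]
Let $\psi$ map the triangle conformally onto the upper half-plane, sending the top, bottom left and bottom right vertices to $-1$, $0$ and $\infty$. Then $\eta_\varepsilon=1/(1+\psi(\varepsilon))$. The angle at the bottom left vertex is $\pi/3$, so $\psi(\varepsilon)\sim c\,\varepsilon^3$ as $\varepsilon\to0$. Therefore (P5) gives
\[
\lim_{\varepsilon\to0}\ \big(2g(\eta_{\varepsilon/\theta})-2g(\eta_\varepsilon)\big)\ =\ 2\cdot\frac{\sqrt3}{4\pi}\cdot3\log\theta\ =\ \kappa\log\theta .
\]

It remains to compare $R_t$ with $R_{t'}$. Every cluster counted by either of them meets $T_m$. If such a cluster avoids row $t$, then it lies in $T_{t-1}$. It is then a cluster in both $T_t$ and $T_{t'}$, and is counted by both $R_t$ and $R_{t'}$. Hence $|R_{t'}-R_t|$ is at most the largest number of disjoint monochromatic paths from $T_m$ to row $t$. By (P1) and the BK inequality, for large $t$,
\[
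\E|R_{t'}-R_t|\ \le\ 2\sum_{k\ge1}(C\varepsilon^\alpha)^k .
\]
Now let $t\to\infty$, and then $\varepsilon\to0$.
\end{proof}

By (\ref{e:rho}) and monotonicity,
\[
(t'-t)\,q(t')\ \le\ \E K_{t'}-\E K_t\ \le\ (t'-t)\,q(t).
\]
The second inequality gives $\liminf t\,q(t)\ge\kappa\log\theta/(\theta-1)$. Given a large $u$, apply the first inequality with $t=\lfloor u/\theta\rfloor$. Then $q(u)\le q(t')$, so $\limsup u\,q(u)\le\kappa\,\theta\log\theta/(\theta-1)$. Letting $\theta\downarrow1$, we get $t\,q(t)\to\kappa$.
\end{proof}

\begin{remark}
In particular, the expected number of colour changes at a site before time $t$ is asymptotic to $\frac{3\sqrt3}{2\pi}\log t$. Van den Berg and Conijn \cite{vdBC} earlier extracted a logarithmic coefficient from scaling limits in a related problem, namely the number of clusters meeting a segment.
\end{remark}

The qualitative conclusion holds far beyond product measures. Some hypothesis is needed, because $\Phi$ fixes every configuration of horizontal stripes.

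\begin{thm}\label{T:general}
Let $\mu$ be a stationary measure under which $\ba$ almost surely has finitely many infinite clusters in $\Z^2$. Then, for every finite $V\subset\Z^2$,
\[
\mu[\ba^t\text{ is constant on }V]\ \longrightarrow\ 1 .
\]
\end{thm}

By the Burton--Keane theorem \cite{BK}, this applies to every stationary measure with finite energy, and so to every stationary Gibbs measure for a finite-range interaction at positive temperature.

\begin{proof}
Draw each site as a hexagon. The hexagon sides which separate opposite colours form disjoint simple curves, closed or bi-infinite, which we call \emph{contours}. If $a_{(k-1,0)}\ne a_{(k,0)}$, let $\gamma_k$ be the piece of contour which starts between these two sites, heads into the half-plane $j\ge0$, and is stopped when it next passes between two sites of the line $j=0$.

\begin{claim}
Almost surely, no $\gamma_k$ is infinite.
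\end{claim}

\begin{proof}[Proof of Claim]
Otherwise, by Poincar\'e recurrence, infinitely many $\gamma_k$ are infinite with positive probability. No infinite $\gamma_k$ contains another, so each contour contains at most two of them. There are then infinitely many bi-infinite contours. But $n$ such contours cut the plane into $n+1$ regions, each of which contains an infinite cluster along its boundary. This contradicts the hypothesis.
\end{proof}

Let $D$ be a cluster counted by $K_t$ which does not contain $0$, and let $(k,0)$ be its leftmost site on the bottom side. Then $\gamma_k$ exists. Suppose that its diameter is less than $d_k:=\frac12\min(k,t-k)-2$. Then the hexagons along $\gamma_k$ all lie in $T_t$, so those on its right belong to $D$. By the choice of $k$, the curve $\gamma_k$ must end to the right of $(k,0)$. It then encloses $D$ and keeps it away from the left side, which is a contradiction. Hence
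\[
\int K_t\,d\mu\ \le\ 1+\sum_{k=1}^t\mu[\gamma_0\text{ exists and has diameter at least }d_k],
\]
and this is $o(t)$ by Claim 1.

By (\ref{e:rho}), the Ces\`aro averages of $q_3$ tend to zero. The rotations of $\mu$ satisfy the same hypothesis, so this is also true of $q_1$, and hence of $\rho$. Lemma \ref{L:mono} now gives $\rho(t)\to0$. The rule $\Phi$ is symmetric in $e_1$ and $e_2$, so $\mu[a^t_0\ne a^t_{e_2}]\to0$ as well. A union bound completes the proof.
\end{proof}

\subsection{Dislocations}

Pivato \cite{Pivato} used eigenfunctions to show that individual dislocations persist. They also limit the rate at which a random population of dislocations can be eliminated. Let $B(r):=\{-r,\dots,r\}^D$.

\begin{prop}\label{P:speed}
Let $\sB$ be a finite alphabet and let $\gA\subseteq\sB^{\Z^D}$ be a subshift. Suppose that $F:\gA\to\mathbb C$ has modulus one, depends only on the coordinates in $B(r)$, and satisfies $F\circ\sigma^{e_1}=\lambda F$ with $\lambda\ne1$. Let $\Psi$ be any CA on $\sB^{\Z^D}$ of radius $R$, and let $\bb$ have any Bernoulli distribution. Then the probability $\delta(t)$ that $\Psi^t(\bb)$ is not $\gA$-admissible on $B(r+1)$ satisfies
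\[
\delta(t)\ \ge\ \frac{|1-\lambda|}{8Rt+8r+6}.
\]
\end{prop}

\begin{proof}
Let $F_k$ be the value of $F$ on the block of $\Psi^t(\bb)$ at $ke_1+B(r)$ if this block is admissible, and let $F_k:=0$ otherwise. If the block at $ke_1+B(r+1)$ is admissible, then $|F_k|=1$ and $F_{k+1}=\lambda F_k$. So $F_n\overline{F_0}=\lambda^n$ outside an event of probability at most $n\delta(t)$. If $n>2(Rt+r)$, then $F_0$ and $F_n$ are independent and identically distributed, and hence
\[
\big|\,|\E F_0|^2-\lambda^n\big|\ \le\ 2n\,\delta(t).
\]
Apply this to $n=2Rt+2r+1$ and to $n+1$, and use the triangle inequality.
\end{proof}

\begin{cor}
The CA defined by $\Psi(\ba)_z:=\maj(a_z,-a_{z+e_1},-a_{z+e_2})$ fixes both checkerboards. Started from the uniform measure, it converges to them with dislocation density
\[
\Prb[\Psi^t(\ba)_0=\Psi^t(\ba)_{e_k}]\ \sim\ \frac{3\sqrt3}{\pi t}\qquad(k=1,2).
\]
No CA converges to the checkerboards from a Bernoulli measure with defect density $o(1/t)$, even if it may use additional symbols.
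\end{cor}

\begin{proof}
Let $\chi_{(i,j)}:=(-1)^{i+j}$. Sitewise multiplication by $\chi$ preserves $\Prb$, and $\Psi(\chi\ba)=\chi\,\Phi(\ba)$. So the first two statements follow from Theorem \ref{T:density}. For the last, apply Proposition \ref{P:speed} with $F(\ba)=a_0$ and $\lambda=-1$.
\end{proof}

\section{The Scaling Limit}\label{S:limit}

Let $H:=\{p\in\R^3\,;\,\tau(p)>0\}$. For real $n\ge1$, define the rescaled spacetime diagram $U_n:H\to\sA$ by $U_n(p):=U(\lceil np\rceil)$, where each coordinate is rounded up. A \emph{box} is a product of three compact intervals. A function on $H$ is \emph{polyhedral} if every box in $H$ can be cut, by finitely many planes of the form $\{p_k=\text{const}\}$, into pieces on whose interiors the function is constant. We define its values on these planes by continuity from below in each coordinate.

We will show that $U_n$ has a polyhedral limit, although the percolation clusters which determine it are fractal. First we need an estimate near the vertex of a triangle. A \emph{sector} is a set $\{w+iu+ju'\,;\,i,j\ge0\}$, where $w$ is a site and $u,u'$ are unit lattice vectors at angle $\pi/3$. The \emph{level} of $w+iu+ju'$ is $i+j$. Let $A(r,R)$ be the trapezoid of sites with levels in $[r,R]$; a \emph{crossing} of it joins level $r$ to level $R$. Let $s_1(r,R)$ be the probability of a $+$ crossing, and let $s_2(r,R)$ be the probability of crossings of both colours.

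\begin{lemma}\label{L:sector}
For each $\varepsilon>0$ there are $c,C>0$ such that, for all integers $1\le r\le R$,
\[
c\,(r/R)^{1+\varepsilon}\ \le\ s_1(r,R)\ \le\ C\,(r/R)^{1-\varepsilon},\qquad s_2(r,R)\ \le\ C\,(r/R)^{3-\varepsilon}.
\]
\end{lemma}

\begin{proof}
Let $M\ge2$ be an integer. Comparison with annular sectors shows that the crossings of the continuum trapezoid $A(1,M)$ have extremal length $\ell=\frac3\pi\log M+O(1)$. Its cross-ratio is therefore $\eta\asymp e^{-\pi\ell}\asymp M^{-3}$. By (P4), for all $r\ge r_0(M)$,
\[
s_1(r,Mr)\asymp M^{-1}\quad\text{and}\quad s_2(r,Mr)\le CM^{-3},
\]
with constants independent of $M$. For the upper bounds, use the independence of the disjoint trapezoids $A(r_j,Mr_j)$, where $r_j=(2M)^jr$. For the lower bound, put $r_j=M^jr$. Ask for a $+$ crossing of each $A(r_j,2Mr_j)$, and for a $+$ path joining the two lateral sides of each $A(r_j,2r_j)$. These paths link up. By RSW and the Harris inequality, each $j$ with $r_j\ge r_0(2M)$ contributes a factor of at least $c/M$. In both cases, the boundedly many small values of $r_j$ affect only the constants. Now take $M$ large in terms of $\varepsilon$.
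\end{proof}

\begin{thm}\label{T:limit}
As $n\to\infty$, the field $U_n$ converges in law to a random field $U_\infty:H\to\sA$, both in $L^1_{\rm loc}(H)$ and in finite-dimensional distributions. Moreover:
\begin{enumerate}
\item[\bf(a)] $U_\infty$ is almost surely polyhedral.
\item[\bf(b)] Its law is invariant under dilations, under permutations of the coordinates, and under translations which preserve $\tau$.
\item[\bf(c)] If $\tau(p)=\tau(p')=t$ and $\|p-p'\|\le t$, then $\Prb[U_\infty(p)\ne U_\infty(p')]\asymp\|p-p'\|/t$.
\end{enumerate}
\end{thm}

\begin{proof}
We first identify the limit, and then bound the number of planes.

\begin{claim}
The finite-dimensional distributions of $U_n$ converge.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $p\in H$ and a large integer $k$. Let $T:=T[\lceil np\rceil]$, of side length $t$, and divide its bottom side into $k$ nearly equal intervals by sites $x_1,\dots,x_{k-1}$. Let $G$ be the event that, for some $j$, the triangle $T$ contains
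\begin{itemize}
\item a $+$ path from the left side to a bottom site at or to the right of $x_j$, and
\item a $+$ path from the far side to a bottom site at or to the left of $x_j$.
\end{itemize}
Two such paths must meet, so $G$ implies $U_n(p)=+$. Conversely, suppose that $U_n(p)=+$ and that $G$ fails. Then all the bottom sites of the Y-cluster lie in one of the $k$ intervals.

Let $\delta:=k^{-1/4}$. If this interval comes within distance $\delta t$ of a vertex, then the Y-cluster joins the $2\delta t$-neighbourhood of that vertex to the opposite side. By (P1), this has probability at most $C\delta^\alpha$. Otherwise, the half-annulus centred on the interval, with radii $2t/k$ and $\delta t/2$, lies in $T$ and is blocked. By (P2), the sum over the intervals of these probabilities is at most $Ck(\delta k)^{-2}=Ck^{-1/2}$.

Thus $G$ approximates $\{U_n(p)=+\}$ with an error whose upper limit in $n$ tends to zero as $k\to\infty$. For fixed $k$, the event $G$ is a Boolean combination of finitely many quad crossings. By (P4), the events $G$ attached to finitely many points $p$ converge jointly in law. The claim follows.
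\end{proof}

Fix a box $Q\subset H$. Call an integer $m$ \emph{active} if $U(p+f_3)\ne U(p)$ for some $p\in\lceil nQ\rceil$ with $p_3=m$.

\begin{claim}
The expected number of active integers is bounded, uniformly in $n$.
\end{claim}

\begin{proof}[Proof of Claim]
Here constants may depend on $Q$. Choose $c_0>0$ with $\tau\ge c_0$ on $Q$, and let $R:=\lfloor c_0n\rfloor$. Suppose that $p$ makes $m$ active. Let $D$ be the Y-cluster of $T[p]$, let $\xi$ be its colour, and let $v\in D$ lie on row $m$. The triangle $T':=T[p+f_3]$ is obtained from $T[p]$ by adding a segment of row $m+1$. Its Y-cluster has colour $-\xi$, so $D$ cannot be extended to this segment. Thus \emph{$D$ is a cluster in $T'$ which avoids row $m+1$.}

Let $w$ be an endpoint of the far side of $T'$ nearest to $v$, and let $S$ be the sector with apex $w$ spanned by two sides of $T'$. Let $\ell\ge1$ be the level of $v$ in $S$, and let $r$ be the power of two with $r\le\ell<2r$. Note that $r\le Cn$. Two events must occur.

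[i] The site $v+e_1$ lies on row $m+1$, at distance at least $(r-1)\sqrt3/2$ from the bottom and left sides of $T'$, both of which $D$ meets. So, if $r\ge16$, the half-annulus in $T'$ with centre $v+e_1$ and radii $2$ and $r/4$ is blocked. By (P2), this has probability at most $Cr^{-2}$. (If $r<16$, we impose no condition, and the bound is trivial.)

[ii] Suppose that $3r<R$. The cluster $D$ joins $v$ to the side of $T'$ opposite $w$, so it crosses the trapezoid $A(2r,R)$ of $S$. One lateral side of this trapezoid lies on row $m+1$. A path of colour $\xi$ between the lateral sides would join $D$ to that row, so there is none. By duality, the trapezoid is also crossed in colour $-\xi$.

Now translate $S$ along row $m+1$ to get the sector $S^*\supseteq S$ in which $v$ has level $2r$. Levels in $S^*$ exceed those in $S$ by $2r-\ell\le r$. So both colours cross the trapezoid $A(3r,R)$ of $S^*$. By Lemma \ref{L:sector}, this has probability at most $C(r/n)^{5/2}$. (If $3r\ge R$, we again impose no condition, and the bound is trivial.)

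These two events are determined by $v$, by $r$, and by which of the two ends of the far side was used; they do not otherwise involve $p$. They are independent, because the half-annulus lies at levels below $3r$ in $S^*$. So a given site $v$ arises in this way with probability at most
\[
C\sum_{r=2^h\le Cn}r^{-2}\,(r/n)^{5/2}\ \le\ Cn^{-2}.
\]
There are $O(n^2)$ possible sites $v$, and distinct active integers give distinct sites.
\end{proof}

By symmetry, Claim 2 also holds for the other two coordinates. Let $\mathcal F_M\subset L^1(Q)$ be the set of $\sA$-valued functions which are constant on the pieces cut out by at most $M$ planes of the form $\{p_k=\text{const}\}$. This set is compact. By Claim 2 and Markov's inequality,
\[
\Prb[\,U_n|_Q\notin\mathcal F_M]\ \le\ C/M .
\]
Countably many boxes suffice to cover $H$ by their interiors. Hence the laws of the $U_n$ are tight in $L^1_{\rm loc}(H)$, and by the portmanteau theorem every subsequential limit is almost surely polyhedral. By Claim 1 and dominated convergence, all joint moments of the bounded variables $\int\varphi\,U_n$, for $\varphi\in C_c(H)$, converge. So the limit is unique. This proves convergence in $L^1_{\rm loc}(H)$, and {\bf(a)}.

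Theorem \ref{T:density} gives $q(t)\le C/(t+1)$. Summing along a lattice path, we get
\begin{equation}\label{e:lip}
\Prb[U_n(p)\ne U_n(p')]\ \le\ C_Q\,\big(\|p-p'\|+1/n\big)\qquad(p,p'\in Q).
\end{equation}
So $U_n(p)$ differs in mean by $O(h+1/n)$ from the average of $U_n$ over the cube $p-[0,h]^3$. The corresponding average of $U_\infty$ tends to $U_\infty(p)$ as $h\to0$. Thus the limits in Claim 1 are the finite-dimensional distributions of $U_\infty$.

{\bf(b)} Dilation invariance holds because $U_n(\theta p)=U_{\theta n}(p)$. The other symmetries are inherited from the lattice, using (\ref{e:lip}) to absorb rounding errors.

{\bf(c)} By (b), we may take $t=1$ and fix $p$. The upper bound then follows from (\ref{e:lip}). Let $h:=p'-p\ne0$. There is an integer $N\le C/\|h\|$ for which the triangles of $p$ and $p+Nh$ are disjoint. Then $U_\infty(p)$ and $U_\infty(p+Nh)$ are independent fair signs. By translation invariance, $1/2\le N\,\Prb[U_\infty(p)\ne U_\infty(p+h)]$.
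\end{proof}

\begin{remark}
In the original coordinates, (a) says the following. At every positive time, the limiting domain boundaries are locally finite unions of segments parallel to $e_1$, $e_2$ or $e_1-e_2$. Segments of the first two kinds stay on fixed lines, while those of the third kind travel towards the southwest. Their corners behave as particles with velocities $0$, $-e_1$ and $-e_2$, which undergo locally finitely many collisions. The linear behaviour in (c) is known in physics as \emph{Porod's law} \cite{Bray}.
\end{remark}

\section{Persistence and Memory}\label{S:memory}

The spin $a^t_0$ depends on the initial spins in $T_t$. We now ask how strongly it depends on each of them, and how likely it is never to have changed.

\begin{thm}\label{T:memory}
For the uniform Bernoulli measure, as $t\to\infty$:
\begin{enumerate}
\item[\bf(a)] $\Prb[a^0_0=a^1_0=\dots=a^t_0]\ =\ t^{-1+o(1)}$.
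\item[\bf(b)] For each $\delta>0$, we have $\E[a_x\,a^t_0]=t^{-5/4+o(1)}$, uniformly over the sites $x\in T_t$ at distance at least $\delta t$ from all three sides.
\item[\bf(c)] $0\le\E[a_0\,a^t_0]\le t^{-3+o(1)}$.
\end{enumerate}
\end{thm}

\begin{proof}
{\bf(a)} The origin is adjacent to both sites of $T_t$ on row $1$. So, by Proposition \ref{P:Y}(c), the probability is exactly $s_1(1,t)$. Apply Lemma \ref{L:sector}.

For (b) and (c), call $x$ \emph{pivotal} if changing $a_x$ changes $a^t_0$. Since $a^t_0$ is an increasing function of $\ba$, we have $\E[a_xa^t_0]=\Prb[x\text{ is pivotal}]$. If $x$ is pivotal, then it belongs to the Y-cluster of $T_t$ for either value of $a_x$. Indeed, a Y-cluster avoiding $x$ would still be monochromatic, and would still meet all three sides, after the change.

{\bf(c)} Thus, if $0$ is pivotal, both colours join row $1$ to row $t$ in $T_t$. This has probability $s_2(1,t)$. Apply Lemma \ref{L:sector}.

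{\bf(b)} Suppose that $x$ is pivotal, and let $D$ be the Y-cluster when $a_x=+$. When $a_x=-$, the components of $D\setminus\{x\}$ are distinct $+$ clusters adjacent to $x$. Together they meet all three sides, but no single one does. So at least two of them reach distance $\delta t$ from $x$. By duality, they are separated by two $-$ arms. Hence
\[
\Prb[x\text{ is pivotal}]\ \le\ \pi_4(\delta t/2).
\]
Conversely, consider four arms from the neighbours of $x$, in the following counterclockwise order.
\begin{itemize}
\item A $+$ arm which ends on the bottom side.
\item A $-$ arm which ends on a $-$ path joining the bottom and far sides near their common vertex.
\item A $+$ arm which ends on a $+$ path joining the far and left sides near their common vertex.
\item A $-$ arm which ends on the left side.
\end{itemize}
Whichever colour $x$ has, it links the two arms of that colour into a connected set meeting all three sides. So $x$ is pivotal. Outside a box of diameter $\delta t/2$ around $x$, the four arms and the two extra paths can be placed in four disjoint corridors of width proportional to $t$. By (P3), this event has probability at least $c(\delta)\,\pi_4(t)$. Both bounds are $t^{-5/4+o(1)}$.
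\end{proof}

So memory is carried away from a fixed site by the drift of the pattern. An observer who moves with velocity $-(e_1+e_2)/3$ compares $a^t_0$ with the initial spin at the centre of $T_t$. Domains have size of order $t$, so this observer measures the autocorrelation exponent $5/4$, which is the value proposed by Fisher and Huse \cite{FH} for Ising-like systems.

Finally, we can make the theorem of \cite{BFMM} quantitative.

\begin{prop}
Let the initial spins be independently $+$ with probability $\beta>1/2$. There are constants $c,C>0$, independent of $\beta$, such that
\[
\Prb_\beta[a^t_0=-]\ \ge\ c\quad\text{for }t\le L(\beta),\qquad
\Prb_\beta[a^t_0=-]\ \le\ Ce^{-ct/L(\beta)}\quad\text{for all }t,
\]
whenever $\beta\le3/4$. Thus Toom's rule detects a bias $\beta-1/2$ in time $(\beta-1/2)^{-4/3+o(1)}$.
\end{prop}

\begin{proof}
Crossings of boundedly many rectangles, with fixed aspect ratios and with sides proportional to $t$, can be arranged to produce a Y-cluster in $T_t$. The lower bound follows from (P6), the Harris inequality and Proposition \ref{P:Y}(a).

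A Y-cluster contains a site $(i,j)$ with $i+j=t$, a site with $i=0$ and a site with $j=0$. So it crosses $[0,t/2]\times[0,t]$ or $[0,t]\times[0,t/2]$ in the short direction. The upper bound follows from (P6).
\end{proof}

\subsection*{Conclusion}

Toom's rule provides a natural two-dimensional CA whose domain boundaries can be analysed exactly. The method depends on the preservation of clusters, and it leaves several questions open.
\begin{enumerate}
\item Noise and asynchronous updating both allow clusters to merge. Do the exponents of Theorems \ref{T:density} and \ref{T:memory} survive?
\item Is there a closed formula for the two-point function of $U_\infty$?
\item For which subshifts is the order $1/t$ in Proposition \ref{P:speed} attained? We have shown this for the checkerboard, but our argument does not apply to a crystal of period three.
\item Is there a comparably simple CA whose domain boundaries can be analysed in dimension three?
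\end{enumerate}

\end{document}
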